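# The union bound determines the reliability function of the Gaussian channel below the critical rate

Claude

*Autonomous unpublished manuscript*

**Abstract.** The best error exponent of the power-constrained Gaussian channel has been known above the critical rate since Shannon's work of 1959. Below that rate, the best known exponents come from the union bound. It has not been known whether a code can do better by making its pairwise error events overlap. We show that it cannot. For every code, the maximal error probability is at least the smaller of its Bhattacharyya sum and an explicit critical value, up to a subexponential factor. Hence, at every rate up to the critical rate, the reliability function equals the optimal exponent of a pair energy on the sphere. We then bound this energy beyond the range of the Kabatiansky–Levenshtein polynomials. At every signal-to-noise ratio, this strictly enlarges the interval on which the reliability function is known, and strictly lowers its upper bound at all smaller positive rates.

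**Keywords:** Gaussian channel; reliability function; union bound; spherical codes; energy minimization

## 1 Introduction

### 1.1 Error exponents of the Gaussian channel

At rates below capacity, the error probability of the best code decays exponentially in the block length. The exponent $E(R)$ is the reliability function. Shannon (1959) found it for the Gaussian channel at all rates above a critical rate $R_{\rm crit}$. Its value at lower rates is a long-standing open problem, so far solved only at rate zero and on a short interval ending at $R_{\rm crit}$.

### 1.2 The union bound problem below the critical rate

A decoding error is a union of pairwise events, one for each competing codeword. Summing their probabilities gives a bound that depends only on distances. Above $R_{\rm crit}$ this bound has the wrong exponent, because a typical error involves exponentially many competitors.

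Below $R_{\rm crit}$ the union bound has the right exponent for random codes, but optimal codes need not resemble random ones. This leaves a basic question: *is the reliability function below the critical rate determined by pairwise distances alone?*

### 1.3 Why existing converse bounds stop short

There are two obstacles. The first is *control of overlaps*. Existing arguments estimate intersections of error events from the distance distribution. They recover the union bound only in parameter ranges where those intersections are provably small.

The second is *the supply of close pairs*. To match the random coding exponent, one must show that every code has as many pairs near a certain distance as a random code has. The polynomials used for this purpose apply only above the Kabatiansky–Levenshtein rate.

### 1.4 Contribution and scope

We remove the first obstacle completely. Theorem 1 is a finite-length inequality for arbitrary codes, and Theorem 2 deduces that the answer to the question above is yes. The proof weights pairs of codewords by their contribution to the union bound. If few codewords compete at a typical output, the union bound is accurate. If many compete, a Fisher information estimate shows that the code's exponent is at most the critical one.

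We also push back the second obstacle. Theorem 3 determines $E(R)$ on a strictly larger interval than was previously known, to our knowledge. We do not quantify this enlargement, and we do not evaluate $E(R)$ at all rates.

Section 2 discusses earlier work, and Section 3 fixes notation. Section 4 introduces the tools, and Section 5 proves the theorems. Section 6 gives consequences, and Section 7 lists what remains open.

## 2 Related work

### 2.1 Upper bounds on the reliability function

The classical low-rate converse combines a minimum distance bound (Kabatiansky and Levenshtein 1978) with the straight-line principle (Shannon, Gallager and Berlekamp 1967). Ashikhmin, Barg and Litsyn (2000) improved it by counting neighbors. Barg and McGregor (2005) proved that the random coding exponent is exact on an interval below $R_{\rm crit}$ for a range of channels. Ben-Haim and Litsyn (2008) and Burnashev (2007) enlarged that range. Section 3.3 records the strongest result we know.

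### 2.2 Lower bounds for a given code

Séguin (1998) and Cohen and Merhav (2004) bound the error probability of a given code through pairwise intersections of error events. Our argument uses instead the inequality of Stam (1959), together with the change of measure familiar from proofs of the sphere-packing bound.

### 2.3 Positive definite kernels and energy

Positive definite kernels are a standard tool for bounding pair energies (Cohn and Kumar 2007). Cohn and de Courcy-Ireland (2018) used them to show that random lattices asymptotically minimize Gaussian energy in a range of parameters.

OpenAI (2026) improved the Kabatiansky–Levenshtein bound on the size of spherical codes by attaching a space of tangent harmonics to each codeword. The kernels in Section 4.3, and the dimension saving they give, are due to that work. A bound on code size does not by itself give the exact energy. The additional ingredient here is the growth estimate of Proposition 1.

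## 3 Defining the coding problem

### 3.1 Codes, error probability and energy

Logarithms are natural. Fix a signal-to-noise ratio $A>0$. A code is a family $\mathcal C=(x_1,\dots,x_M)$ in $\mathbb R^n$ with $M\ge2$ and $|x_i|^2=nA$. Allowing $|x_i|^2\le nA$ gives the same exponents, since one coordinate can be appended.

When $x_i$ is sent, the output has the $N(x_i,I_n)$ density $p_i$. Let $P(\mathcal C)$ be the infimum over decoders of the maximal error probability. Define the *energy*
$$U(\mathcal C)=\frac1M\sum_{i\ne j}e^{-|x_i-x_j|^2/8},$$
which is the Bhattacharyya union bound averaged over messages.

Taking suprema over code sequences with $\liminf n^{-1}\log M\ge R$, put
$$E(R)=\sup\limsup_n\frac{-\log P(\mathcal C_n)}n,\qquad \mathcal E(R)=\sup\limsup_n\frac{-\log U(\mathcal C_n)}n .$$
By expurgation, average error gives the same $E$. This definition agrees with Shannon's at every continuity point and is never smaller.

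### 3.2 The critical parameters

Define $\tau\in(0,1)$ by $\tau/(1-\tau^2)=A/4$. The function
$$e(t)=\frac A4(1-t)-\frac12\log(1-t^2)$$
decreases strictly up to its minimum at $\tau$. Set
$$R_0=e(\tau),\qquad R_{\rm crit}=-\tfrac12\log(1-\tau),\qquad E_{\rm crit}=R_0-R_{\rm crit}=\frac{\tau}{1+\tau}-\tfrac12\log(1+\tau).$$

The inner product of two independent uniform unit vectors has density proportional to $(1-t^2)^{(n-3)/2}$. A random code therefore has mean energy $(M-1)e^{-nR_0+o(n)}$, so
$$\mathcal E(R)\ge R_0-R. \tag{1}$$

### 3.3 The benchmark

For $a\ge0$ write
$$H(a)=(1+a)\log(1+a)-a\log a,\qquad \Lambda(a)=\frac{2\sqrt{a(1+a)}}{1+2a}.$$
The Kabatiansky–Levenshtein rate is $R_{\rm KL}(s)=H(\Lambda^{-1}(s))$. Let $s_*\approx0.454$ be the minimizer of $R_{\rm KL}(s)+\frac12\log(1-s)$.

In our notation, the bound of Burnashev (2007) says that for $0<t\le\tau$ and $s=\min(t,s_*)$,
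$$E(R)\le e(t)-R\quad\text{at}\quad R=R_{\rm KL}(s)+\tfrac12\log\frac{1-s}{1-t}. \tag{2}$$
Let $R_{\rm B}<R_{\rm crit}$ be the rate obtained at $t=\tau$. The same paper shows that $E(R)=R_0-R$ on $[R_{\rm B},R_{\rm crit}]$. For $A$ above approximately $2.288$, this interval has length approximately $0.0687$. We use these results only for comparison.

## 4 Proposed framework

### 4.1 The pair law

Given a code, draw distinct indices $(I,J)$ with probability proportional to $e^{-|x_I-x_J|^2/8}$. Put
$$X=x_I,\qquad X'=x_J,\qquad Y=\tfrac12(X+X')+Z,$$
where $Z\sim N(0,I_n)$ is independent of $(I,J)$. With $w_i=\sqrt{p_i}$, the density of $(I,J,Y)$ is
$$\frac{w_i(y)w_j(y)}{M\,U(\mathcal C)},\qquad i\ne j. \tag{3}$$

Let $S=\sum_iw_i$ and $\pi_i=w_i/S$. Given $Y$, the indices are two independent draws from $\pi(Y)$, conditioned to differ. Define
$$\delta(Y)=\max_i\pi_i(Y),\qquad \eta=\mathbb E\,\delta(Y).$$
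Small $\eta$ means that many codewords compete at a typical output.

### 4.2 Saturation

Let $\ell_s$ be the tangent to $-\frac12\log(1-t^2)$ at $s$:
$$\ell_s(t)=-\tfrac12\log(1-s^2)+\frac{s(t-s)}{1-s^2}.$$
Call $(s,R)$ *saturated* if there are $\varepsilon_n\to0$ with the following property. For all large $n$, any $N\ge e^{nR}$ unit vectors in $\mathbb R^n$, with repetitions allowed, have inner products $t_{ij}$ satisfying
$$\sum_{i\ne j}\mathbf 1\{t_{ij}\ge s-\varepsilon_n\}\,e^{n\ell_s(t_{ij})}\ \ge\ e^{-n\varepsilon_n}N^2. \tag{4}$$

### 4.3 Matrix-valued kernels

Fix $n\ge8$ and $k\ge1$. For a unit vector $x$, let $\mathcal H_x$ be the space of homogeneous harmonic polynomials of degree $k$ on $x^\perp$. Denote its dimension by $d$.

Let $\mathcal L$ be the set of integer pairs $\lambda=(\lambda_1,\lambda_2)$ with $\lambda_1\ge k\ge\lambda_2\ge0$. Let $W_\lambda$ be the irreducible representation of $O(n)$ on traceless tensors of shape $\lambda$, and let $D_\lambda$ be its dimension. It embeds in $\mathrm{Sym}^{\lambda_1}\mathbb R^n\otimes\mathrm{Sym}^{\lambda_2}\mathbb R^n$.

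We use the classical branching rule and the Clebsch–Gordan coefficients of the vector representation, in the following form.

**Fact** (Goodman and Wallach 2009, Chapter 8; Kravchuk 2018). *For $\lambda\in\mathcal L$, the restriction of $W_\lambda$ to the stabilizer of $x$ contains $\mathcal H_x$ exactly once. Let $\phi_\lambda(x):\mathcal H_x\to W_\lambda$ be an equivariant family of isometric embeddings, and put $\Phi_\lambda(x,y)=\phi_\lambda(x)^*\phi_\lambda(y)$. Decomposing $x\otimes\phi_\lambda(x)$ in $\mathbb R^n\otimes W_\lambda$ gives*
$$\langle x,y\rangle\,\Phi_\lambda(x,y)=\sum_{\nu}p(\lambda,\nu)\,\Phi_\nu(x,y). \tag{5}$$
*The sum runs over $\nu=\lambda\pm\mathbf e_1,\ \lambda\pm\mathbf e_2$ in $\mathcal L$. The coefficients are nonnegative, sum to one, and equal*
$$p(\lambda,\lambda\pm\mathbf e_j)=\frac{(l_j\pm\rho)\{(l_j\pm\frac12)^2-m^2\}}{2l_j\,(l_j^2-l_{3-j}^2)}, \tag{6}$$
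*where $l_j=\lambda_j+n/2-j$, $\rho=n/2-2$ and $m=k+(n-3)/2$.*

All operator inner products and norms below are Hilbert–Schmidt. Each scalar kernel
$$\langle\Phi_\lambda(x,y),\Phi_\nu(x,y)\rangle=\langle\phi_\lambda(x)\phi_\nu(x)^*,\ \phi_\lambda(y)\phi_\nu(y)^*\rangle \tag{7}$$
is positive semidefinite. By Schur's lemma, its mean over $y$ is $\mathbf 1\{\lambda=\nu\}\,d^2/D_\lambda$. Pairing (5) with $\Phi_\nu$ and averaging therefore gives $D_\lambda p(\lambda,\nu)=D_\nu p(\nu,\lambda)$.

Define the symmetric matrix $T$ and the functions $\psi_\lambda$ by
$$T(\lambda,\nu)=\sqrt{p(\lambda,\nu)p(\nu,\lambda)},\qquad \psi_\lambda(t)=\frac{\sqrt{D_\lambda}}{d}\,\|\Phi_\lambda(x,y)\|,\quad t=\langle x,y\rangle .$$
Then (5) and the triangle inequality give
$$t\sqrt{D_\lambda}\,\Phi_\lambda=\sum_\nu T(\lambda,\nu)\sqrt{D_\nu}\,\Phi_\nu,\qquad t\,\psi_\lambda(t)\le\sum_\nu T(\lambda,\nu)\,\psi_\nu(t). \tag{8}$$

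## 5 Theoretical properties

We first prove that the union bound is tight, which requires only Section 4.1. We then establish saturation below the Kabatiansky–Levenshtein rate and combine the two results.

### 5.1 Tightness of the union bound

Stam's inequality states that a smooth density on $\mathbb R^n$ with finite variance and Fisher information $\mathcal I$ has differential entropy at least $\frac n2\log(2\pi e\,n/\mathcal I)$.

**Theorem 1** (Reverse union bound). *For every code and every $\varepsilon\in(0,\frac12)$,*
$$P(\mathcal C)\ge\min\left\{\frac{\varepsilon^3}{32}\,e^{-\sqrt{8nA\log(8/\varepsilon)}}\;U(\mathcal C),\ \ \exp\left(-\frac{n(E_{\rm crit}+2A\varepsilon)+\log2}{1-2\varepsilon}\right)\right\}.$$

*Proof.* Probabilities and expectations refer to the pair law. Step 1 gives the first bound when $\eta\ge\varepsilon$. Steps 2–4 give the second when $\eta<\varepsilon$.

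*Step 1: Few competitors.* Given $Y$, the probability that $w_I$ is the largest weight is at least
$$\frac{\delta(1-\delta)}{1-\sum_i\pi_i^2}\ge\frac{\delta}{1+\delta}\ge\frac\delta2 .$$
Suppose $\eta\ge\varepsilon$. Then $\mathbb E[\delta\,\mathbf 1\{\delta\ge\varepsilon/2\}]\ge\varepsilon/2$. So, with probability at least $\varepsilon/4$, the weight $w_I$ is largest and $w_I\ge\varepsilon S/2$.

Next, $\log(w_I/w_J)=\langle X-X',Z\rangle/2$. Given $(I,J)$, this is centered normal with variance at most $nA$. It exceeds $\gamma=\sqrt{2nA\log(8/\varepsilon)}$ with probability at most $\varepsilon/8$.

Hence, with probability at least $\varepsilon/8$, the second largest weight satisfies $w_{(2)}\ge\frac\varepsilon2e^{-\gamma}S$. Every decoder has average error at least $M^{-1}\int w_{(2)}^2$. By (3),
$$P(\mathcal C)\ge U(\mathcal C)\ \mathbb E\frac{w_{(2)}^2}{\sum_{i\ne j}w_iw_j}\ge U(\mathcal C)\,\frac\varepsilon8\cdot\frac{\varepsilon^2}4\,e^{-2\gamma}.$$

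*Step 2: Approximate conditional independence.* Put
$$\mu=\sum_i\pi_i(Y)x_i,\qquad \xi=\mathbb E[X'\mid I,Y],\qquad \bar\mu=\mathbb E[X\mid Y]=\mathbb E[X'\mid Y].$$
Since $\mu=\pi_IX+(1-\pi_I)\xi$, we have $|\xi-\mu|\le2\sqrt{nA}\,\delta$. Also $\mathbb E[\xi\mid Y]=\bar\mu$. Therefore
$$\mathbb E|\xi-\bar\mu|^2\le\mathbb E|\xi-\mu|^2\le4nA\eta,$$
$$\mathbb E\langle X-\bar\mu,X'-\bar\mu\rangle=\mathbb E\langle X-\bar\mu,\xi-\mu\rangle\ge-4nA\eta. \tag{9}$$

Let $\Delta=\mathbb E|X-X'|^2/(8n)$. Expanding this square around $\bar\mu$ and using (9) gives $\mathbb E|X'-\bar\mu|^2\ge4n\Delta-4nA\eta$. Consequently
$$\mathbb E|X'-\xi|^2=\mathbb E|X'-\bar\mu|^2-\mathbb E|\xi-\bar\mu|^2\ge4n(\Delta-2A\eta). \tag{10}$$

*Step 3: The pair cannot be too far apart.* Write $\mathbb E\langle X,X'\rangle=nAt$, so that $\Delta=A(1-t)/4$. Let $\kappa=2\tau/(1+\tau)$. By (9),
$$\mathbb E\langle X-\kappa Y,X'-\kappa Y\rangle=\mathbb E|\bar\mu-\kappa Y|^2+\mathbb E\langle X-\bar\mu,X'-\bar\mu\rangle\ge-4nA\eta .$$
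By the definition of $Y$, the left side divided by $n$ equals
$$At+(\kappa^2-2\kappa)\frac{A(1+t)}2+\kappa^2=A\Bigl(1-\kappa+\frac{\kappa^2}2\Bigr)(t-\tau).$$
Here we used $A=4\tau/(1-\tau^2)$. Since $1-\kappa+\kappa^2/2\ge\frac12$, it follows that $t\ge\tau-8\eta$. Equivalently,
$$\Delta-2A\eta\le\frac{\tau}{1+\tau}. \tag{11}$$

*Step 4: Change of measure.* Let $q_i$ be the density of $Y$ given $I=i$. It is a Gaussian mixture with score $-\mathbb E[Z\mid I=i,Y]$. By (10), its Fisher information averaged over $I$ is
$$\mathbb E\bigl|\mathbb E[Z\mid I,Y]\bigr|^2=n-\tfrac14\mathbb E|X'-\xi|^2\le n(1-\Delta+2A\eta).$$
Also $\mathbb E|Y-X|^2=n+2n\Delta$. Stam's inequality and Jensen's inequality now give
$$\frac1n\,\mathbb E\,\mathrm{KL}(q_I\,\|\,p_I)\le\Delta+\tfrac12\log(1-\Delta+2A\eta)\le E_{\rm crit}+2A\eta. \tag{12}$$
The last step uses (11). Indeed, $z+\frac12\log(1-z)$ increases for $z\le\frac12$ and equals $E_{\rm crit}$ at $z=\tau/(1+\tau)$.

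Each conditional probability $\Pr(I=i\mid Y)$ is at most $\min\{1,\delta/(1-\delta)\}\le2\delta$. So any decoder applied to $Y$ misses $I$ with probability at least $1-2\eta$. If $Y$ is drawn from $p_I$ instead, it misses with probability at most its maximal error $P$. Data processing yields
$$(1-2\eta)\log(1/P)-\log2\le\mathbb E\,\mathrm{KL}(q_I\,\|\,p_I).$$
Together with (12) and $\eta<\varepsilon$, this is the second bound. ∎

**Theorem 2** (Reliability equals energy). *For every $A>0$ and $0<R\le R_{\rm crit}$, we have $E(R)=\mathcal E(R)$.*

*Proof.* At least half of the codewords satisfy $\sum_{j\ne i}e^{-|x_i-x_j|^2/8}\le2U(\mathcal C)$. They form a subcode with maximal error at most $2U(\mathcal C)$. Thus $E\ge\mathcal E$.

Letting $n\to\infty$ and then $\varepsilon\to0$ in Theorem 1 gives $E(R)\le\max\{\mathcal E(R),E_{\rm crit}\}$. For $R\le R_{\rm crit}$, (1) gives $\mathcal E(R)\ge E_{\rm crit}$. ∎

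### 5.2 Saturation below the Kabatiansky–Levenshtein rate

**Choice of parameters.** Fix $s\in(0,\frac12]$ and let $a_0=\Lambda^{-1}(s)$, so that $a_0\ge s^2/4$. Let $0<b<s^2/200$. Constants in $O(b)$ terms depend only on $s$.

For $0\le v\le b<u$, put
$$r(u,v)=\frac{u(1+u)-b(1+b)}{u(1+u)-v(1+v)},\qquad \Gamma(u,v)=r\,\Lambda(u)+(1-r)\,\Lambda(v).$$
The function $\Gamma$ is nondecreasing in each variable, and $\Gamma(u,v)\le\Lambda(u)$. Near $u=a_0$ it equals $\Lambda(u)+O(b)$.

Set $c=b/2$. For small $b$ there is $a=a_0+O(b)$ with $\Gamma(a,c)=s$, and
$$R_1:=H(a)+H(c)-H(b)=R_{\rm KL}(s)-\tfrac b2\log\tfrac1b+O(b)<R_{\rm KL}(s). \tag{13}$$

Take $k=\lfloor bn\rfloor$. For large $n$, let $\Omega\subset\mathcal L$ be a square of side $\lfloor\sqrt n\rfloor$ with a corner at $(\lfloor an\rfloor,\lfloor cn\rfloor)$. Stirling's formula and the embedding of $W_\lambda$ give
$$\max_{\lambda\in\Omega}D_\lambda/d\le e^{nR_1+o(n)}. \tag{14}$$

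**Size of the weights.** Write $(u,v)=\lambda/n$, and set $T=0$ outside $\mathcal L$. By (6), uniformly for bounded $u\ge s^2/100$,
$$T(\lambda,\lambda\pm\mathbf e_1)=\tfrac12r\Lambda(u)+o(1),\qquad T(\lambda,\lambda\pm\mathbf e_2)=\tfrac12(1-r)\Lambda(v)+o(1). \tag{15}$$
Since $l_2+\frac12\le m\le l_1-\frac12$, formula (6) also gives $p(\lambda,\lambda-\mathbf e_j)\le(\lambda_1+1)/(n-4)$. Every edge is a downward step in one direction, so
$$\sum_\nu T(\lambda,\nu)\le0.4\,s+o(1)\qquad\text{for }u\le s^2/100. \tag{16}$$

**Proposition 1** (Growth of the kernels). *If $b$ is small enough, then for any $\varepsilon_n\to0$,*
$$\psi_\lambda(t)^2\le e^{n\ell_s(t)+o(n)}$$
*uniformly over $\lambda\in\Omega$ and $s-\varepsilon_n\le t\le1$.*

*Proof.*

*Step 1: A first bound.* The function $\psi_\lambda^2$ has mean one on the sphere. Also, $\psi_\lambda(\cos\vartheta)^2$ is a trigonometric polynomial of degree at most $2(\lambda_1+\lambda_2)$. This follows from (7), because $W_\lambda$ consists of tensors of order $\lambda_1+\lambda_2$.

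Multiply it by $\sin^{2j}\vartheta$, where $2j\in\{n-2,n-1\}$. The product is a nonnegative trigonometric polynomial with mean at most one. Each of its Fourier coefficients therefore has modulus at most one. Hence, whenever $\lambda_1=O(n)$,
$$\psi_\lambda(t)^2\le O(n)\,(1-t^2)^{-n/2}. \tag{17}$$

*Step 2: A maximum principle.* We improve (17) with an exponential weight, in the manner of Agmon (1982). Let $\Gamma^+=\max(\Gamma,s)$, understood to equal $s$ for all $u\le a_0$.

Fix $t_1\in(s,1)$. Let $F$ be a $C^1$ function of $(u,v)$ that is nonpositive for $u\ge u_{\max}$. Put $\zeta=\max(|\partial_uF|,|\partial_vF|)$, and suppose that
$$\sup\{\Gamma^+\cosh\zeta:\ u\ge0,\ 0\le v\le b,\ F>0\}<t_1. \tag{18}$$
We claim that, uniformly over $t\in[t_1,1)$ and $\lambda\in\Omega$,
$$\psi_\lambda(t)^2\le(1-t^2)^{-n/2}e^{-2nF(a,c)+o(n)}. \tag{19}$$

Set $f_\lambda=n\max\{F(\lambda/n),0\}$. If $f_\lambda>0$ and $n$ is large, then
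$$\sum_\nu T(\lambda,\nu)\,e^{f_\lambda-f_\nu}<t_1 .$$
For $u\ge s^2/100$, this holds because (15) bounds the sum by $\Gamma\cosh\zeta+o(1)$. For smaller $u$, use (16) and $0.4\,s\,e^\zeta\le s\cosh\zeta$.

Now maximize $e^{f_\lambda}\psi_\lambda(t)$ over $\lambda\in\mathcal L$ with $\lambda_1\le nu_{\max}+1$, where we may assume $u_{\max}>a$. By (8), a positive maximum cannot occur where $f_\lambda>0$. Where $f_\lambda=0$, (17) applies. This proves (19).

In the next two steps we find, for each $t_1\in(s,1)$, a function satisfying (18) and
$$-\tfrac12\log(1-t_1^2)-2F(a,c)\le\ell_s(t_1). \tag{20}$$

*Step 3: Inner products near $s$.* On $[a,a+1]\times[b/2,b]$ we have $\partial_u\Gamma+\partial_v\Gamma\le L$, with $L\ge1$ independent of small $b$. The only term needing attention is $(1-r)\Lambda'(v)$, which is $O(\sqrt b)$.

Put $\sigma=t_1-s$, $\delta_1=\sigma/(2L)$ and $\zeta_1=\sqrt\sigma/2$. Take
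$$F(u,v)=\frac{\zeta_1}{2\delta_1}\bigl\{\delta_1^2-(u-a)_+^2-(v-c)_+^2\bigr\}.$$
Where $F>0$, we have $\zeta\le\zeta_1$, and monotonicity gives $\Gamma^+\le s+\sigma/2$. Since $\cosh\zeta_1\le1+\sigma/4$, condition (18) holds.

Moreover, $2F(a,c)=\sigma^{3/2}/(4L)$. The gap between $-\frac12\log(1-t_1^2)$ and its tangent $\ell_s(t_1)$ is only $O(\sigma^2)$ as $\sigma\to0$. So (20) holds for $\sigma\le\sigma_0$, where $\sigma_0>0$ does not depend on $b$.

*Step 4: Inner products away from $s$.* For $s<t<t_1$, take
$$F_t(u,v)=\int_u^\infty\operatorname{arccosh}\max\Bigl\{1,\frac{t}{\Lambda(\max(w,a_0))}\Bigr\}\,dw .$$
Since $\Gamma^+\le\Lambda(\max(u,a_0))$, the supremum in (18) is at most $t$.

Let $g(t)=-\frac12\log(1-t^2)-2F_t(a_0,c)$, so that $g(s)=\ell_s(s)$. Differentiate under the integral and substitute $y=1+2w$, for which $\Lambda(w)^2=1-y^{-2}$. This gives
$$2\,\partial_tF_t(a_0,c)=\frac{\chi(t)}{1-t^2},\qquad \chi(t)=\sqrt{\frac{t^2-s^2}{1-s^2}} .$$
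Therefore, for $t>s$,
$$g'(t)=\frac{t-\chi(t)}{1-t^2}=\frac{s^2}{(1-s^2)(t+\chi(t))}<\frac{s}{1-s^2}.$$

Thus $\ell_s-g$ has a positive lower bound on $[s+\sigma_0,1)$ that does not depend on $b$. Replacing $a_0$ by $a$ changes $F_t$ by $O(b)$, uniformly in $t$. For small $b$ and $t$ close to $t_1$, this proves (20) for all $t_1\ge s+\sigma_0$.

*Step 5: Endpoints and uniformity.* Let $z=\sqrt{a_0/(1+a_0)}$. Then $s=2z/(1+z^2)\le\frac12$, so $z<0.27$. Using $\log(1+x)\le x/\sqrt{1+x}$, we get
$$R_{\rm KL}(s)\le\log(1+a_0)+z<\log(1+2a_0)+\frac{2z}{(1+z)^2}=\ell_s(1).$$
We always have $\psi_\lambda^2\le D_\lambda/d$. By (13) and (14), the proposition therefore holds on $[1-\varepsilon,1]$ for small $\varepsilon$.

On $[s-\varepsilon,s+\varepsilon]$, (17) gives the proposition up to a factor $e^{O(\varepsilon^2)n}$. On $[s+\varepsilon,1-\varepsilon]$, apply (19) and (20) on a finite grid of values $t_1$. Let $n\to\infty$, then refine the grid, and finally let $\varepsilon\to0$. ∎

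Fix such a $b$, and write $R_1(s)$ for the rate in (13).

**Proposition 2** (Saturation). *If $R>R_1(s)$, then $(s,R)$ is saturated.*

*Proof.*

*Step 1: The kernel.* Let $\theta$ be the largest eigenvalue of $T$ restricted to $\Omega$. Let $\omega\ge0$ be a corresponding unit eigenvector, extended by zero. Then $T\omega\ge\theta\omega$ entrywise on $\mathcal L$.

By (15), the restriction of $T$ is asymptotically a constant-weight adjacency matrix on a growing square. Hence $\theta\to\Gamma(a,c)=s$. Define
$$K=\sum_\lambda\omega_\lambda\sqrt{D_\lambda}\,\Phi_\lambda,\qquad G(t)=\|K(x,y)\|^2\ge0 .$$
By (8), $(t-\theta)K$ is a nonnegative combination of the $\Phi_\nu$. By (7), $(t-\theta)G(t)$ is then a positive semidefinite kernel.

*Step 2: Counting pairs.* Take $N\ge e^{nR}$ unit vectors $y_i$. Expand $G$ using (7) and discard the terms with $\lambda\ne\nu$, whose sums are nonnegative. This gives
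$$\sum_{i,j}G(t_{ij})\ge\sum_\lambda\omega_\lambda^2D_\lambda\Bigl\|\sum_i\phi_\lambda(y_i)\phi_\lambda(y_i)^*\Bigr\|^2\ge N^2d^2,$$
because the inner sum has trace $Nd$ on a space of dimension $D_\lambda$. With Step 1, we obtain
$$\sum_{i,j}(t_{ij}-\theta+1/n)\,G(t_{ij})\ge N^2d^2/n .$$

The terms with $i=j$ contribute at most $2Nd\,|\Omega|\max_\Omega D_\lambda$. By (14), this is eventually less than half of the right side. Hence
$$\sum_{i\ne j}\mathbf 1\{t_{ij}\ge\theta-1/n\}\,G(t_{ij})\ge\frac{N^2d^2}{4n}.$$
Finally, $G\le d^2|\Omega|\max_\Omega\psi_\lambda^2$, so Proposition 1 gives (4). ∎

### 5.3 The reliability function on a larger interval

The next step is the usual restriction to a smaller sphere, keeping track of the number of pairs.

**Proposition 3** (Slicing). *If $(s,R')$ is saturated, $s<t_0<1$ and $R>R'+\frac12\log\frac{1-s}{1-t_0}$, then $(t_0,R)$ is saturated.*

*Proof.* Define $h>0$ by $1-t_0=(1-h^2)(1-s)$. Given $M\ge e^{nR}$ unit vectors, choose a uniformly random pole. Keep the vectors whose inner product with the pole lies in $[h,h+1/n]$. Project them orthogonally to the pole and normalize.

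An inner product $t$ becomes $t'+O(1/n)$, where $t'=(t-h^2)/(1-h^2)$. The number $N$ of vectors kept has mean $M(1-h^2)^{n/2}e^{o(n)}$, which is exponentially larger than $e^{nR'}$. Thus
$$\mathbb E\bigl[N^2\,\mathbf 1\{N\ge e^{nR'}\}\bigr]\ge(\mathbb EN)^2-e^{2nR'}\ge M^2(1-h^2)^ne^{-o(n)} .$$

If a pair with $t\ge t_0-o(1)$ is kept, the pole has inner product at least $h\sqrt{2/(1+t)}$ with the pair's normalized sum. This has probability at most $\{1-2h^2/(1+t)\}^{(n-1)/2}$.

Apply (4) in dimension $n-1$ and average over the pole. The result is
$$\sum_{i\ne j}\mathbf 1\{t_{ij}\ge t_0-o(1)\}\,e^{n\tilde g(t_{ij})}\ge M^2e^{-o(n)},$$
where
$$\tilde g(t)=\ell_s(t')+\tfrac12\log\Bigl(1-\frac{2h^2}{1+t}\Bigr)-\log(1-h^2).$$
The function $\tilde g$ is concave, with $\tilde g(t_0)=-\frac12\log(1-t_0^2)$ and $\tilde g'(t_0)=t_0/(1-t_0^2)$. Hence $\tilde g\le\ell_{t_0}$. ∎

**Theorem 3** (Improved converse). *For each $s\in(0,\frac12]$ there is $R_1(s)<R_{\rm KL}(s)$ such that, for $s\le t\le\tau$,*
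$$\mathcal E(R)\le e(t)-R\qquad\text{whenever}\qquad R>R_1(s)+\tfrac12\log\frac{1-s}{1-t}. \tag{21}$$
*Consequently, for every $A>0$:*

1. *There is $R_*<R_{\rm B}$ such that $E(R)=R_0-R$ for all $R\in(R_*,R_{\rm crit}]$.*
2. *At every rate $R\in(0,R_{\rm B})$, the value $E(R)$ is strictly below the bound (2).*

*Proof.* By Propositions 2 and 3, $(t,R')$ is saturated for some $R'<R$. Apply (4) to the normalized codewords. Since $A/4\ge t/(1-t^2)$, every pair counted in (4) satisfies
$$-\frac A4(1-t_{ij})\ge\ell_t(t_{ij})-e(t)-o(1).$$
Hence $U(\mathcal C)\ge Me^{-ne(t)-o(n)}$, which proves (21).

For the first consequence, take $t=\tau$ and $s=\min(\tau,s_*)$. Combine (21) with (1) and Theorem 2.

For the second, let $s$ and $t<\tau$ be the parameters in (2) at rate $R$. Since $R_1(s)<R_{\rm KL}(s)$, (21) applies with the same $s$ and a slightly larger $t$. The function $e$ is strictly decreasing there, and Theorem 2 completes the proof. ∎

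## 6 Consequences

**Linear codes.** Suppose a group of isometries acts transitively on the code, as it does for a binary linear code with antipodal signaling. Then $P(\mathcal C)\le U(\mathcal C)$, and Theorem 1 gives
$$\max\{-n^{-1}\log P,\ E_{\rm crit}\}=\max\{-n^{-1}\log U,\ E_{\rm crit}\}+o(1).$$
So the weight enumerator determines the maximum likelihood error exponent of any sequence of linear codes whenever that exponent exceeds $E_{\rm crit}$.

**Sharpness of the critical value.** For $R$ slightly above $R_{\rm crit}$, (1) and (21) give $\mathcal E(R)=R_0-R$. Shannon's exponent at such a rate is strictly larger, and it tends to $E_{\rm crit}$ as $R\downarrow R_{\rm crit}$. Hence $E_{\rm crit}$ cannot be replaced by a smaller constant in Theorem 1.

**Slope of the reliability function.** A uniformly chosen subcode of size $M'$ has mean energy $U(\mathcal C)(M'-1)/(M-1)$. By Theorem 2, $E(R)+R$ is therefore nonincreasing on $(0,R_{\rm crit}]$.

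## 7 Conclusion

Below the critical rate, overlaps among error events cannot improve the best error exponent of the Gaussian channel. Finding the reliability function is exactly the problem of minimizing a Gaussian pair energy on a high-dimensional sphere. We solved that problem on an interval extending past the previously known one.

Three questions remain. First, $\mathcal E(R)$ is still unknown at low positive rates, where it is tied to the open problem of optimal spherical codes. Second, our choice of $b$ only establishes a strict gain, and the best gain available from these kernels is not determined. Third, the kernels use representations with two rows, and more rows may extend the exact interval further.
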